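\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Rb}{\overline R}
\newcommand{\cLM}{c_{\mathrm{LM}}}
\newcommand{\fps}[1]{[\![#1]\!]}
\newcommand{\pw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
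\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title[Lech bounds and log canonicity]{Lech Bounds and Log Canonicity in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $d$-dimensional local ring $R$ is semistable in Mumford's sense if $e(I)\leq(d+1)!\,\ell(R\fps T/I)$ for every ideal $I$ of finite colength in $R\fps T$. We prove that semistable excellent $\QQ$-Gorenstein local rings satisfying $(S_2)$ and $(G_1)$ are semi-log canonical, in every dimension and every characteristic, mixed characteristic included. Ma and Smirnov proved this in characteristic zero using the minimal model program. Our argument also extends to all characteristics Odaka's theorem that K-semistable varieties are semi-log canonical. Without the $\QQ$-Gorenstein hypothesis, we show in both cases that all pluricanonical forms have logarithmic poles. The main step is a uniform bound for the log discrepancies of the Rees valuations of valuation ideals. In the opposite direction, we prove that $F$-pure complete intersections of characteristic two are semistable in every dimension.
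\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lech's inequality and semistability}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$. By Lech's inequality \cite{Lech}, the \emph{Lech--Mumford constant}
\[
 \cLM(R)=\sup_{\sqrt I=\m}\frac{e(I)}{d!\,\ell(R/I)}
\]
lies between $1$ and $e(R)$. Chen and Liu \cite{CL} recently proved a conjecture of Huneke, Ma, Quy, and Smirnov \cite{HMQS}: if $\widehat R$ has isolated singularities, then the ratio above is at most $1+\varepsilon$ once the colength is large. To leading order, therefore, Lech's inequality cannot distinguish an isolated singularity from a regular point. We show that the next term detects log canonicity.

The question comes from geometric invariant theory. Mumford calls $R$ \emph{semistable} if $\cLM(R\fps T)=1$. He showed that the local rings at closed points of an asymptotically Chow semistable variety are semistable \cite[Proposition~3.12]{Mum}, and he and Shah \cite{Shah} studied which singularities can occur in dimensions one and two. The numbers $\cLM(R\fps{T_1,\dots,T_n})$ are nonincreasing in $n$, and Ma and Smirnov \cite{MS} call $R$ \emph{lim-stable} if they tend to $1$. Semistable rings are lim-stable.

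Ma and Smirnov proved that a lim-stable $\QQ$-Gorenstein ring satisfying $(S_2)$ and $(G_1)$ is semi-log canonical, provided that it is essentially of finite type over a field of characteristic zero. They also treated surfaces in other characteristics, and normal numerically $\QQ$-Gorenstein rings in characteristic zero; see \cite[Theorems~A and~B]{MS} and the discussion there. Like Odaka's earlier work \cite{Oda}, their proof obtains a destabilizing ideal from a log canonical modification \cite{OX}. Such modifications come from the minimal model program, which in positive and mixed characteristic is available only in low dimensions. We remove the restrictions on the characteristic and on the canonical divisor.

To state the result, suppose that $R$ is reduced, excellent, $(S_2)$, and $(G_1)$, and has a dualizing complex. Let $\Rb$ be its normalization and $D$ the conductor divisor on $\Spec\Rb$. A \emph{pluricanonical form on $R$} is a section $\sigma$ of $\cO(r(K_{\Rb}+D))$, for some $r\geq1$, that is nonzero on every component. For a divisorial valuation $v=\ord_E$ over $\Rb$, put
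\begin{equation}\label{eq:A}
 A_\sigma(v)=1+\tfrac1r\ord_E(\sigma),
\end{equation}
where $\sigma$ is viewed as a rational $r$-canonical form on a normal model containing $E$. We say that $\sigma$ has \emph{logarithmic poles} if $A_\sigma(v)\geq0$ for all $v$.

If all pluricanonical forms have logarithmic poles, then $D$ is reduced, so $R$ has at most nodes in codimension one. If $R$ is $\QQ$-Gorenstein and $\sigma$ is a generator, then $A_\sigma$ is the log discrepancy function of $(\Rb,D)$. In that case the condition says exactly that $R$ is semi-log canonical.

\begin{theorem}\label{thm:main}
Let $(R,\m)$ be an excellent local ring of dimension $d\geq2$ that has a dualizing complex and satisfies $(S_2)$ and $(G_1)$. If $R$ is semistable, or only lim-stable, then $R$ is reduced and every pluricanonical form on $R$ has logarithmic poles. In particular, if $R$ is $\QQ$-Gorenstein, then it is semi-log canonical.
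\end{theorem}

There is no condition on the residue field. Dimensions zero and one are covered by \cite[Theorem~D]{MS}. For a normal Cohen--Macaulay complex singularity, the case $r=1$ and \cite{KSS} show that lim-stability implies the Du Bois property.

The same ideals destabilize projective varieties. The last assertion of the next theorem is due to Odaka \cite{Oda} in characteristic zero.

\begin{theorem}\label{thm:K}
Let $X$ be a reduced equidimensional projective scheme of dimension $d\geq2$ over an algebraically closed field of arbitrary characteristic, satisfying $(S_2)$ and $(G_1)$. If $(X,L)$ is K-semistable for some ample $L$, then every pluricanonical form on $\cO_{X,x}$ has logarithmic poles, for every closed point $x$. In particular, if $X$ is $\QQ$-Gorenstein, then it is semi-log canonical.
\end{theorem}

\subsection{The second coefficient}

Let $R$ be as in Theorem~\ref{thm:main} and reduced. For an $\m$-primary ideal $\fa$ and a real number $s$, let
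\[
 \fa\pw s=\{f\in R: w(f)\geq s\,w(\fa)\text{ for every Rees valuation $w$ of $\fa$}\}.
\]
For positive integers $s$ this is the integral closure of $\fa^s$. We measure the average slack in Lech's inequality along this filtration by
\begin{equation}\label{eq:Sigma}
 \Sigma(\fa)=\lim_{t\to\infty}\frac{2}{t^d}\int_0^t\bigl(d!\,\ell(R/\fa\pw s)-e(\fa)s^d\bigr)\,ds.
\end{equation}
The limit exists by Proposition~\ref{prop:RR}. Both theorems above follow from our main technical result.

\begin{theorem}\label{thm:criterion}
Let $(R,\m)$ be a reduced excellent local ring of dimension $d\geq2$ that has a dualizing complex and satisfies $(S_2)$ and $(G_1)$. If $\Sigma(\fa)\geq0$ for every $\m$-primary ideal $\fa$, then every pluricanonical form on $R$ has logarithmic poles. If $R$ is $\QQ$-Gorenstein, then
\[
 R\text{ is semi-log canonical}\iff \Sigma(\fa)\geq0\text{ for every $\m$-primary ideal }\fa.
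\]
\end{theorem}

The destabilizing ideals are explicit. Suppose that $R$ is normal and $\QQ$-Gorenstein, and let $v$ be a divisorial valuation centered at $\m$, with log discrepancy $A(v)$. Theorem~\ref{thm:approx} shows that the ideals $\fa_m=\{f\in R:v(f)\geq m\}$ satisfy
\begin{equation}\label{eq:intro-approx}
 \lim_{m\to\infty}\frac{\Sigma(\fa_m)}{m^{d-1}}=\vol(v)\,A(v),
 \qquad\text{where}\quad \vol(v)=\lim_{m\to\infty}\frac{d!\,\ell(R/\fa_m)}{m^d}.
\end{equation}
This is a local counterpart, valid in all characteristics, of the special Fujita approximations proposed by Li \cite{Li} and constructed by Trusiani \cite{Tru} for big line bundles on complex projective manifolds.

\subsection{The constant one and attainment}

Formula \eqref{eq:intro-approx} also limits the rings for which the $\varepsilon$ in the theorem of Chen and Liu can be omitted.

\begin{theorem}\label{thm:lech-stable}
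Let $(R,\m)$ be an excellent normal local ring of dimension $d\geq2$ with a dualizing complex. Suppose that $e(I)\leq d!\,\ell(R/I)$ for all $\m$-primary ideals of sufficiently large colength. Then $A_\sigma(v)\geq1$ for every pluricanonical form $\sigma$ and every divisorial valuation $v$ centered at $\m$. If moreover $R$ has isolated singularities, then it is canonical when it is $\QQ$-Gorenstein, and pseudo-rational when it is Cohen--Macaulay.
\end{theorem}

For surfaces, and in characteristic zero, compare \cite[Theorem~B(b)]{MS}. It follows that $\cLM(R)>1$ for every such isolated singularity that is $\QQ$-Gorenstein but not canonical, or Cohen--Macaulay but not pseudo-rational. By the attainment theorem of \cite{CL}, the constant $\cLM(R)$ is then attained and rational.

\subsection{A converse in characteristic two}

Semi-log canonical rings need not be semistable, since semistability forces $e(R)\leq(d+1)!$. The examples of semistable rings in high dimension given in \cite[Theorem~D]{MS} are simple normal crossings and generic determinantal rings of maximal minors. The next result supplies a large class.

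\begin{theorem}\label{thm:two}
Every $F$-pure local complete intersection of characteristic $2$ is semistable.
\end{theorem}

For complete intersections of characteristic $2$, semistability thus lies between $F$-purity and semi-log canonicity. We do not know whether Theorem~\ref{thm:two} holds in odd characteristic. It does have consequences in characteristic zero.

\begin{example}\label{ex:complex}
Let $f\in\mathbb Z[x_1,\dots,x_n]$ vanish at the origin, and suppose that some squarefree monomial has odd coefficient in $f$. Then $\mathbb C\fps{x_1,\dots,x_n}/(f)$ is semistable. This applies, for example, to the Calabi--Yau cones $x_1^n+\dots+x_n^n+\lambda x_1\cdots x_n=0$ with $n\geq3$ and $\lambda$ odd. See Section~\ref{sec:examples}.
\end{example}

\subsection{Outline of the proof of Theorem~\ref{thm:criterion}}

Suppose for simplicity that $R$ is normal and $\QQ$-Gorenstein. Riemann--Roch gives $\Sigma(\fa)=\sum_w d_w(\fa)A(w)$, where $w$ runs over the Rees valuations of $\fa$ and $d_w(\fa)$ is the degree of the corresponding exceptional divisor. A log canonical modification would provide an ideal whose Rees valuations all have $A(w)<0$. We start instead from a single $v$ with $A(v)<0$ and take its valuation ideals $\fa_m$. The algebra $\bigoplus\fa_m$ need not be finitely generated, and $\fa_m$ may have many Rees valuations other than $v$. Two estimates show that they are negligible.

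First, there is a fixed $z\neq0$ with $|A(w)|\leq w(z)$ for all Rees valuations $w$ of all the $\fa_m$; see Proposition~\ref{prop:bound}. The obstacle here is wild ramification. Bhatt's vanishing theorem provides a canonical form with the order along $w$ that the Jacobian of a minimal reduction would have in characteristic zero. A big Cohen--Macaulay algebra then lets us extract an approximate $d$-th root of its coefficient.

Second, $\sum_{w\neq v}d_w(\fa_m)w(z)=o(m^{d-1})$ for every fixed $z$; see Proposition~\ref{prop:concentration}. Together these give \eqref{eq:intro-approx}. When $R$ is not normal, we add finitely many valuations close to the conductor. They make the ideals descend to $R$ at an arbitrarily small cost. Resolution of singularities is used only for surfaces.

\subsection{Notation and conventions}

Apart from big Cohen--Macaulay algebras and a valuation ring in Section~\ref{sec:examples}, rings are Noetherian. The condition $(G_1)$ means Gorenstein in codimension at most one. The residue field of $R$ is $k$.

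Let $R$ be an excellent normal local domain with fraction field $K$ and a dualizing complex. A \emph{model} is a normal integral scheme that is projective and birational over $\Spec R$. A \emph{divisorial valuation} is the order function of a prime divisor on a model, so its value group is $\mathbb Z$. A \emph{rational form of weight $r$} is a nonzero element of $(\omega_R\otimes K)^{\otimes r}$. We write $\dv\sigma$ for its divisor on $\Spec R$ and define $A_\sigma$ by \eqref{eq:A}. Thus $A_{f\sigma}(v)=A_\sigma(v)+v(f)/r$. For reduced rings these notions are applied to each component of the normalization.

For a $\QQ$-divisor $W=\sum n_PP$ on $\Spec\Rb$, we put $e(\fa;W)=\sum n_P\,e(\fa;\Rb/P)$. Lengths and multiplicities of $\Rb$-modules are computed over $R$, and degrees are computed over $k$.

\section{Reductions and Riemann--Roch}

\subsection{Preliminary results}

Let $R$ be as in Theorem~\ref{thm:criterion}. It is equidimensional, being catenary and $(S_2)$. The map $R\to\widehat R$ is regular. It therefore preserves the hypotheses and commutes with the formation of normalizations, conductors, and canonical sheaves. A prime divisor on a model pulls back to a nonzero reduced divisor, and is unchanged if it lies over the closed point. Primary ideals, their colengths, and their Rees valuations also correspond. It is thus enough to prove Theorem~\ref{thm:criterion} and the first assertion of Theorem~\ref{thm:lech-stable} for complete rings.

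In the next two lemmas, $R$ is a complete normal local domain of dimension $d\geq2$. By the Cohen--Gabber theorem \cite[Th\'eor\`eme~7.1]{GO}, every complete local domain is finite and generically separable over a regular local subring.

\begin{lemma}\label{lem:trace}
Let $(Q,\n)\subseteq R$ be such a subring, and view the trace as an element $\Tr\in\Hom_Q(R,Q)=\omega_R$. Then $A_{\Tr}(v)\geq d\,v(\n)$ for every divisorial valuation $v$ centered at $\m$. Equality holds if $\operatorname{char}k=0$ and $v$ is a Rees valuation of $\n R$.
\end{lemma}

\begin{proof}
Write $v|_Q=c\,u$, where $u$ is a divisorial valuation over $Q$ with log discrepancy $A_Q(u)$. The different has order at least $c-1$ at $v$, with equality in residue characteristic zero. Hence $A_{\Tr}(v)\geq c\,A_Q(u)$, with equality in that case. Since a regular system of parameters of $Q$ defines a log canonical pair, $A_Q(u)\geq d\,u(\n)$. Equality holds for the $\n$-adic order valuation. Every Rees valuation of $\n R$ lies over this one, because the normalized blowup of $\n R$ is finite over the blowup of $\n$.
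\end{proof}

The second lemma approximates a divisor by divisors over the closed point.

\begin{lemma}\label{lem:tilt}
Let $E$ be a prime divisor on a model, not lying over the closed point. Let $w$ be the valuation of a prime divisor over the closed point on the normalized blowup of $\m\cO_E$. There are divisorial valuations $u_b$, $b\geq1$, centered at $\m$, such that:
\begin{enumerate}
\item[(i)] $\min\{b,w(f|_E)\}\leq u_b(f)\leq w(f|_E)$ for $f\in R$, where $w(0)=\infty$;
\item[(ii)] for each rational form $\sigma$, the number $A_\sigma(u_b)-b\,A_\sigma(\ord_E)$ is constant for $b\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The valuation ring $\cO_w$ is essentially of finite type over $R$. To the coordinate ring of an affine neighborhood of the center of $w$ on the model, adjoin lifts of finitely many elements that generate $\cO_w$ up to localization. Localizing gives a domain $C$ with a prime $\fp$ such that $C_\fp$ is the valuation ring of $\ord_E$ and $C/\fp=\cO_w$. By catenarity, $\dim C=2$.

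Take a resolution of $\Spec C$ \cite{Lip}. The strict transform of $V(\fp)$ is isomorphic to $\Spec\cO_w$. At its closed point, choose regular parameters $x,y$ with $x$ defining $E$. Let $u_b$ be the monomial valuation with $u_b(x)=b$ and $u_b(y)=1$. The ideal $\{u_b\geq j\}$ reduces to $(y^j)$ modulo $x$, which gives (i).

A nonzero element of this regular local ring has the form $x^i(\epsilon y^j+xh)$ with $\epsilon$ a unit, and its value is $bi+j$ for $b>j$. A generator $\tau$ of the canonical module has $A_\tau(u_b)=b+1$ and $A_\tau(\ord_E)=1$. Writing $\sigma=f\tau^r$ with $f\in K$ proves (ii).
\end{proof}

\subsection{A formula for the second coefficient}

Now let $R$ be complete and as in Theorem~\ref{thm:criterion}. Let $\fa$ be $\m$-primary, and let $Z$ be the normalized blowup of $\fa\Rb$. Write $\cL=\fa\cO_Z=\cO_Z(-H)$ with $H=\sum_w w(\fa)F_w$, where $w$ runs over the Rees valuations. Put $d_w(\fa)=(\cL^{d-1}\cdot F_w)>0$, and put $d_w(\fa)=0$ for all other divisorial valuations. Rees's degree formulas \cite{Rees61} state that
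\begin{equation}\label{eq:rees}
 e(\fa)=\sum_w d_w(\fa)\,w(\fa),\qquad e(\fa;\dv f)=\sum_w d_w(\fa)\,w(f)
\end{equation}
for every unit $f$ of the total ring of fractions. The next proposition is an asymptotic Riemann--Roch formula of the kind used in \cite{Oda,MS}. We prove it in the generality that we need.

\begin{proposition}\label{prop:RR}
For every rational form $\sigma$ of weight $r$,
\begin{equation}\label{eq:formula}
 \Sigma(\fa)=\sum_w d_w(\fa)A_\sigma(w)-e\bigl(\fa;D+\tfrac1r\dv\sigma\bigr).
\end{equation}
The integral in \eqref{eq:Sigma} equals $\frac12\Sigma(\fa)t^d+O(t^{d-1})$, and
\begin{equation}\label{eq:integer}
 d!\,\ell(R/\overline{\fa^n})-e(\fa)n^d=\frac d2\Bigl(\Sigma(\fa)-\sum_wd_w(\fa)\Bigr)n^{d-1}+O(n^{d-2}).
\end{equation}
\end{proposition}

\begin{proof}
For a coherent sheaf $\mathcal G$ on $Z$, consider the polynomial
\[
 P_{\mathcal G}(n)=\chi(\mathcal G\otimes^{\mathbf L}\cO_H\otimes\cL^n).
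\]
It is additive in $\mathcal G$ and has degree less than $\dim\operatorname{Supp}\mathcal G$. Define an additive function $\delta$ on Weil divisors of $Z$ by $\delta(F_w)=-d_w(\fa)$, and by $\delta(W)=e(\fa;\Rb/P)$ if $W$ is the strict transform of $V(P)$. For every prime divisor $W$ we have $P_{\cO_W}(n)=\delta(W)n^{d-2}/(d-2)!+O(n^{d-3})$. By d\'evissage, every Weil divisor $W$ satisfies
\begin{equation}\label{eq:twist}
 P_{\cO(W)}(n)=P_{\cO}(n)+\delta(W)\frac{n^{d-2}}{(d-2)!}+O(n^{d-3}).
\end{equation}

The Grothendieck dual of $\cO_H\otimes\cL^n$ is $\omega_Z^\bullet\otimes^{\mathbf L}\cO_H\otimes\cL^{-n-1}[-1]$. Since $Z$ is normal, $\omega_Z^\bullet$ agrees with $\omega_Z[d]$ outside codimension two. Therefore
\[
 P_\cO(n)=(-1)^{d-1}P_{\omega_Z}(-n-1)+O(n^{d-3}).
\]
Together with \eqref{eq:twist}, this determines the second coefficient:
\[
 P_\cO(n)=e(\fa)\frac{(n+\frac12)^{d-1}}{(d-1)!}-\frac{\delta(K_Z)}2\,\frac{n^{d-2}}{(d-2)!}+O(n^{d-3}).
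\]

Let $0\leq\theta<1$, and put $W=-\lceil\theta H\rceil$; only finitely many such divisors occur. Put $\fb_s=H^0(Z,\cO(-\lceil sH\rceil))\subseteq\Rb$, so that $\fa\pw s=R\cap\fb_s$. By Serre vanishing, $\ell(\fb_{n+\theta}/\fb_{n+1+\theta})=P_{\cO(W)}(n)$ for $n\gg0$. Summing over $n$ gives
\[
 \ell(\Rb/\fb_{n+\theta})=\frac{e(\fa)}{d!}n^d+\Bigl(\sum_wd_w(\fa)\lceil\theta w(\fa)\rceil-\frac{\delta(K_Z)}2\Bigr)\frac{n^{d-1}}{(d-1)!}+O(n^{d-2}).
\]

To obtain $\ell(R/\fa\pw{n+\theta})$, we subtract $\ell(\Rb/(R+\fb_{n+\theta}))$. There is a constant $c$ with $\fa^{n+1}\Rb\subseteq\fb_{n+\theta}\subseteq\fa^{n-c}\Rb$. At each height one prime of $R$, the Gorenstein property shows that $\Rb/R$ has half the length of $\Rb$ modulo the conductor. The term to be subtracted is therefore $\frac12e(\fa;D)n^{d-1}/(d-1)!+O(n^{d-2})$.

Let $\Sigma'$ denote the right side of \eqref{eq:formula}. Computing $r\delta(K_Z)$ with the divisor of $\sigma$ on $Z$, we find
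\[
 \ell(R/\fa\pw{n+\theta})=\frac{e(\fa)}{d!}n^d+\Bigl(\frac{\Sigma'}2+\sum_wd_w(\fa)\bigl(\lceil\theta w(\fa)\rceil-\tfrac12\bigr)\Bigr)\frac{n^{d-1}}{(d-1)!}+O(n^{d-2}).
\]
The mean of $\lceil\theta w(\fa)\rceil-\frac12$ over $\theta$ is $w(\fa)/2$. By \eqref{eq:rees}, the integral over $[n,n+1]$ of the integrand in \eqref{eq:Sigma} is thus $\frac d2\Sigma'n^{d-1}+O(n^{d-2})$. Summation proves the first two assertions, and $\theta=0$ gives \eqref{eq:integer}.
\end{proof}

We use \eqref{eq:formula} to define $\Sigma(\fb)$ also for ideals $\fb\subseteq\Rb$ whose radical is the Jacobson radical. It depends only on the integral closure of $\fb$, and $\Sigma(\fb^n)=n^{d-1}\Sigma(\fb)$.

\section{Log discrepancies of Rees valuations}\label{sec:bound}

\noindent\textbf{Standing hypotheses.}
In Sections~\ref{sec:bound} and~\ref{sec:concentration}, $(R,\m,k)$ is a complete normal local domain of dimension $d\geq2$. We fix distinct divisorial valuations $v_1,\dots,v_h$ centered at $\m$ and positive integers $a_1,\dots,a_h$, and put
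\[
 K_m=\{f\in K:v_i(f)\geq ma_i\text{ for all }i\},\qquad \fa_m=R\cap K_m.
\]

We use the following three results.
\begin{enumerate}
\item[(V)] Suppose that $\operatorname{char}k>0$. Let $Y$ be integral and proper over $R$, and let $\cL$ be a big and semiample line bundle on $Y$. For $i<\dim Y$, every class in $H^i\mathbf R\Gamma_\m\mathbf R\Gamma(Y,\cL^{-1})$ vanishes on some finite surjective cover of $Y$. This is Bhatt's vanishing theorem \cite{Bha20}, in the form of \cite[Corollary~3.7]{BMP}.
\item[(S)] If $\operatorname{char}k>0$ and $g\colon W\to\mathbb P^n_k$ is proper and surjective, then $\cO\to\mathbf Rg_*\cO_W$ splits. For finite $g$ this follows from the direct summand theorem \cite{Hoc73}, and the general case then follows from \cite[Theorem~1.4]{Bha12}.
\item[(B)] Every complete local domain $S$ has a balanced big Cohen--Macaulay algebra $B$ \cite{HH92,And}. Such a $B$ is flat over any regular local subring over which $S$ is finite \cite[6.7]{HH92}, and $IB\cap S\subseteq\overline I$ for every ideal $I\subseteq S$ \cite{Hoc94}.
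\end{enumerate}

\subsection{Canonical forms of prescribed order}

In positive residue characteristic, the proof of the next lemma adapts the method for lifting sections in \cite[\S7]{BMP}.

\begin{lemma}\label{lem:form}
Let $\fa$ be an $\m$-primary ideal and $w$ a Rees valuation of $\fa$. There is a nonzero $\eta\in\omega_R$ such that
\[
 A_\eta(w)=d\,w(\fa),\qquad A_\eta(v_i)\geq d\,v_i(\fa)\quad(1\leq i\leq h).
\]
\end{lemma}

\begin{proof}
Choose a model $Y$ on which $\cL=\fa\cO_Y$ is invertible and on which $w$ and all $v_i$ appear as divisors. Let $F$ be the divisor of $w$, and let $E$ be the sum of all prime divisors over the closed point. It suffices to find a global section of $\cO_Y(K_Y+E)\otimes\cL^d$ that generates this sheaf at the generic point of $F$.

The existence of such a section can be checked after the regular faithfully flat base change from $R$ to the completion of $R[T]_{\m R[T]}$, under which $F$ remains integral. We may thus assume that $k$ is infinite. Let $(f_1,\dots,f_d)$ be a minimal reduction of $\fa$. If $\operatorname{char}k=0$, apply Lemma~\ref{lem:trace} to $k\fps{f_1,\dots,f_d}\subseteq R$ and take $\eta=\Tr$.

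Suppose that $\operatorname{char}k>0$. The $f_j$ generate $\cL$ and define a morphism $F\to\mathbb P^{d-1}_k$, which is surjective because $d_w(\fa)>0$. Let $\xi\in H^{d-1}(F,\cL^{-d}|_F)$ be the pullback of a generator of $H^{d-1}(\mathbb P_k^{d-1},\cO(-d))$. By (S), the class $\xi$ remains nonzero on every finite surjective cover of $F$.

Write $\mathbb H^i=H^i\mathbf R\Gamma_\m\mathbf R\Gamma(Y,-)$, and consider the exact sequence
\[
 \mathbb H^{d-1}(\cL^{-d})\to H^{d-1}(F,\cL^{-d}|_F)\to\mathbb H^d(\cL^{-d}(-F))\xrightarrow{\ \alpha\ }\mathbb H^d(\cL^{-d}).
\]
The bundle $\cL$ is globally generated, and it is big because $Y$ is birational over $R$. By (V), any class in the first group vanishes on a finite cover $Y'\to Y$. Its image in the second group then vanishes on $F\times_YY'$. Hence $\xi$ is not in the image of the first map, and $\alpha$ is not injective.

By local and Grothendieck duality, the Matlis dual of $\mathbb H^d(\mathcal G)$ is $\Hom(\mathcal G,\omega_Y)$. The dual of $\alpha$ is thus the inclusion
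\[
 H^0(Y,\cO_Y(K_Y)\otimes\cL^d)\subseteq H^0(Y,\cO_Y(K_Y+F)\otimes\cL^d),
\]
and it is strict. Any element outside the smaller module is a section of the required kind.
\end{proof}

\subsection{Approximate roots}

The next lemma follows the comparison of symbolic and ordinary powers by Hochster and Huneke \cite{HH02}, with (B) in place of Frobenius.

\begin{lemma}\label{lem:roots}
Let $S$ be a complete normal local domain. There is a nonzero $z\in S$ such that
\[
 z^nS(-nW)\subseteq\overline{S(-W)^n}
\]
for every effective Weil divisor $W$ and every $n\geq1$.
\end{lemma}

\begin{proof}
Choose a regular local subring $Q$ over which $S$ is finite and generically separable. Clearing denominators in the separability idempotent, we find an element $\sum_j\alpha_j\otimes\beta_j\in S\otimes_QS$ that is killed by $s\otimes1-1\otimes s$ for all $s\in S$ and satisfies $z:=\sum_j\alpha_j\beta_j\neq0$. For any $S$-module $B$, multiplication by $z$ factors as
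\[
 B\xrightarrow{\ \iota\ }S\otimes_QB\longrightarrow B,\qquad \iota(y)=\sum_j\alpha_j\otimes\beta_jy.
\]
Both maps are $S$-linear when $S$ acts on the first factor of $S\otimes_QB$.

Put $I=S(-W)$ and let $0\neq g\in S(-nW)$. Choose a root $y=g^{1/n}$, let $S'$ be the normalization of $S[y]$, and let $B$ be a balanced big Cohen--Macaulay $S'$-algebra. The semilocalization of $S$ at the components of $W$ is a principal ideal domain, and $y$ divided by a generator of $I$ is integral over it. Hence $uy\in IS'$ for some $u\in S$ lying in no component of $W$. This $u$ is a nonzerodivisor on $S/I$.

By (B), the module $N=S\otimes_QB$ is flat over $S$. From $u\,\iota(y)\in IN$ we therefore get $\iota(y)\in IN$. Thus $zy\in IB\cap S'\subseteq\overline{IS'}$, and $z^ng\in\overline{I^nS'}\cap S=\overline{I^n}$.
\end{proof}

We deduce a uniform approximation property of the $\fa_m$. For smooth varieties in characteristic zero, a stronger statement is due to Ein, Lazarsfeld, and Smith \cite{ELS}.

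\begin{lemma}\label{lem:subadditive}
There is a nonzero $z_0\in R$ such that
\[
 w(\fa_{nm})\geq n\bigl(w(\fa_m)-w(z_0)\bigr)
\]
for all $m,n\geq1$ and all divisorial valuations $w$.
\end{lemma}

\begin{proof}
Each $v_i$ is a Rees valuation of some $\m$-primary ideal, so all of them are Rees valuations of the product $\fq$ of these ideals. In the normal Rees algebra $\mathcal R=\bigoplus_{j\geq0}\overline{\fq^j}t^j$, the valuation $v_i$ corresponds to a homogeneous height one prime $\fp_i$. The order of $ft^j$ along $\fp_i$ is $v_i(f)-jv_i(\fq)$. With $W=\sum a_i[\fp_i]$, it follows that
\[
 \fa_m\subseteq\mathcal R(-mW)\subseteq\fa_mR[t]\qquad(m\geq1).
\]

The completion of $\mathcal R$ at its homogeneous maximal ideal is $S=\prod_j\overline{\fq^j}t^j\subseteq R\fps t$, which is normal by excellence. If $W_S$ is the flat pullback of $W$, then $\mathcal R(-mW)S=S(-mW_S)$. Lemma~\ref{lem:roots} therefore gives a nonzero $z\in R\fps t$ such that $z^n\fa_{nm}$ is integral over $\fa_m^nR\fps t$ for all $m,n$.

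Extend $w$ to a valuation on $R\fps t$ by taking the least value of a coefficient. Then $n\,w(z)+w(\fa_{nm})\geq n\,w(\fa_m)$. Any nonzero coefficient $z_0$ of $z$ has the required property.
\end{proof}

\subsection{The uniform bound}

\begin{proposition}\label{prop:bound}
For every rational form $\sigma$, there is a nonzero $z\in\m$ such that
\[
 |A_\sigma(w)|\leq w(z)
\]
for every $m\geq1$ and every Rees valuation $w$ of $\fa_m$.
\end{proposition}

\begin{proof}
Replacing $\sigma$ by another rational form changes $A_\sigma(w)$ by a fixed rational multiple of $w(f)$, for a fixed $f\in K^\times$. It is therefore enough to prove a lower bound for one form and an upper bound for another. Lemma~\ref{lem:trace} gives $A_{\Tr}(w)\geq0$.

For the upper bound, choose a rational form $\eta_0$ of weight one with $\omega_R\subseteq R\eta_0$. After dividing it by an element of a high power of $\m$, we have $A_{\eta_0}(v_i)\leq0$ for all $i$. Let $w$ be a Rees valuation of $\fa_m$, and write the form provided by Lemma~\ref{lem:form} as $\eta=g\eta_0$ with $g\in R$. Then $v_i(g)\geq A_\eta(v_i)\geq dma_i$, so $g\in\fa_{dm}$. By Lemma~\ref{lem:subadditive},
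\[
 A_{\eta_0}(w)=d\,w(\fa_m)-w(g)\leq d\,w(\fa_m)-w(\fa_{dm})\leq w(z_0^d).\qedhere
\]
\end{proof}

\section{Concentration of degrees}\label{sec:concentration}

We use two theorems of Cutkosky, which extend results of \cite{LM,KK} to arbitrary fields.
\begin{enumerate}
\item[(C1)] For a graded family $(I_m)$ of ideals primary to the maximal ideal of a complete local domain $S$ of dimension $n>0$, the sequences $n!\,\ell(S/I_m)/m^n$ and $e(I_m)/m^n$ converge to the same limit \cite[Theorem~6.5]{Cut}.
\item[(C2)] Let $(G_m)$ be a graded linear series on an integral projective scheme of dimension $n$ over a field. Suppose that $n!\dim G_m/m^n\to\gamma>0$. For $m\gg0$, the closed image $Y_m$ of the rational map defined by $G_m$ has dimension $n$, and $\deg Y_m/m^n\to\gamma$ \cite[\S8]{Cut}.
\end{enumerate}

\subsection{The limiting degrees}

For a height one prime $P$ of $R$, (C1) allows us to define
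\[
 \mu(P)=\lim_{m\to\infty}\frac{(d-1)!\,\ell(R/(P+\fa_m))}{m^{d-1}}=\lim_{m\to\infty}\frac{e(\fa_m;R/P)}{m^{d-1}}.
\]
We extend $\mu$ linearly to $\QQ$-divisors. Put $G^i_m=\fa_m/\{g\in\fa_m:v_i(g)>ma_i\}$.

\begin{lemma}\label{lem:gamma}
The limits $\gamma_i=\lim_m(d-1)!\dim_kG^i_m/m^{d-1}$ exist, and
\begin{equation}\label{eq:gamma}
 \mu(\dv f)=\sum_i\gamma_iv_i(f)\quad(f\in K^\times),\qquad
 \sum_ia_i\gamma_i=\lim_{m\to\infty}\frac{d!\,\ell(R/\fa_m)}{m^d}.
\end{equation}
\end{lemma}

\begin{proof}
For a nonzero fractional ideal $\fb$, put $N_\fb(m)=\ell(\fb/(\fb\cap K_m))$ and $\dv\fb=\sum_P\ord_P(\fb)P$. We claim that
\begin{equation}\label{eq:fractional}
 N_\fb(m)=N_R(m)-\mu(\dv\fb)\frac{m^{d-1}}{(d-1)!}+o(m^{d-1}).
\end{equation}
Using prime filtrations, it suffices to compare nonzero fractional ideals $\fb'\subset\fb=\fb'+Ry$ with $\fb/\fb'\cong R/P$ for a prime $P\neq0$. We have
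\[
 N_\fb(m)-N_{\fb'}(m)=\ell(R/J_m),\qquad J_m=\{f\in R:fy\in\fb'+(\fb\cap K_m)\}.
\]
There is a constant $c$ with $P+\fa_{m+c}\subseteq J_m$. Since $\fa_1^m\subseteq\fa_m$, this gives $\ell(R/J_m)=O(m^{d-2})$ when $P$ has height at least two.

If $P$ has height one, then $\fb_P=yR_P$ and $\fb'_P=yPR_P$. Choose $z\in R\setminus P$ with $z\fb\subseteq Ry$. Then $z\fb'\subseteq Py$, so after increasing $c$ we have
\[
 P+\fa_{m+c}\subseteq J_m\subseteq(P+\fa_{m-c}):z.
\]
The colength of the last ideal differs from that of $P+\fa_{m-c}$ by $\ell(R/(P+zR+\fa_{m-c}))=O(m^{d-2})$. Hence $(d-1)!\,\ell(R/J_m)/m^{d-1}\to\mu(P)$, which proves \eqref{eq:fractional}.

Now take $\fb=f^{-1}R$. Then $N_\fb(m)$ is the colength of
\[
 \{g\in R:v_i(g)\geq ma_i+v_i(f)\text{ for all }i\}.
\]
So the homomorphism $f\mapsto\mu(\dv f)$ factors through $(v_1,\dots,v_h)\colon K^\times\to\mathbb Z^h$, which is surjective by weak approximation. Define $\gamma_i$ as the value on the $i$-th basis vector. Applying \eqref{eq:fractional} to that vector gives the asserted limit for $\dim_kG_m^i$. Applying it to $(a_1,\dots,a_h)$ gives the leading term of $\ell(\fa_m/\fa_{m+1})$, and summation yields the last identity.
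\end{proof}

\begin{proposition}\label{prop:concentration}
For every $i$ and every nonzero $z\in\m$,
\[
 \lim_{m\to\infty}\frac{d_{v_i}(\fa_m)}{m^{d-1}}=\gamma_i,\qquad
 \sum_{w\notin\{v_1,\dots,v_h\}}d_w(\fa_m)\,w(z)=o(m^{d-1}).
\]
\end{proposition}

\begin{proof}
Realize $v_i$ by a prime divisor $E_i$ on a model $Y$. It is projective over $k$ of dimension $d-1$. For a sufficiently ample Cartier divisor $H$, there is an effective Weil divisor $W\sim E_i+H$ that does not contain $E_i$. Then $W-E_i$ is Cartier, and $\fa_m\subseteq H^0(Y,\cO(ma_i(W-E_i)))$. Restriction to $E_i$ identifies $(G^i_m)_m$ with a graded linear series on $E_i$.

Suppose that $\gamma_i>0$ and $m\gg0$, so that $v_i(\fa_m)=ma_i$. On a higher model where $\fa_m$ becomes an invertible sheaf $\cL$, the space $G^i_m$ generates the restriction of $\cL$ to the strict transform of $E_i$. By the projection formula, the degree of that restriction is $d_{v_i}(\fa_m)$. It is at least the degree of the image of the map defined by $G_m^i$. By (C2),
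\begin{equation}\label{eq:liminf}
 \liminf_m d_{v_i}(\fa_m)/m^{d-1}\geq\gamma_i,
\end{equation}
and this is trivial if $\gamma_i=0$.

On the other hand, \eqref{eq:rees} and \eqref{eq:gamma} give
\[
 \frac1{m^{d-1}}\sum_wd_w(\fa_m)\,w(z)=\frac{e(\fa_m;\dv z)}{m^{d-1}}\longrightarrow\mu(\dv z)=\sum_i\gamma_iv_i(z).
\]
All terms on the left are nonnegative and $v_i(z)>0$. Comparison with \eqref{eq:liminf} proves both assertions.
\end{proof}

\subsection{The approximation theorem}

\begin{theorem}\label{thm:approx}
For every rational form $\sigma$,
\[
 \lim_{m\to\infty}\frac1{m^{d-1}}\sum_wd_w(\fa_m)A_\sigma(w)=\sum_{i=1}^h\gamma_iA_\sigma(v_i).
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:concentration} to the element $z$ of Proposition~\ref{prop:bound}.
\end{proof}

For a single valuation $v$ with $a_1=1$, Lemma~\ref{lem:gamma} gives $\gamma_1=\vol(v)$. Formula \eqref{eq:intro-approx} now follows from \eqref{eq:formula}. Moreover $\vol(v)>0$, because $v$ is bounded above by a multiple of the $\m$-adic order by the Izumi--Rees theorem \cite{Rees89}.

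\section{Destabilizing ideals}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may assume that $R$ is complete. If $R$ is $\QQ$-Gorenstein and semi-log canonical, apply \eqref{eq:formula} to a form with $\dv\sigma=-rD$ to get $\Sigma(\fa)\geq0$.

For the other assertions, let $\sigma$ be a pluricanonical form of weight $r$ with $A_\sigma(v)<0$ for some divisorial $v$. We construct $\fa$ with $\Sigma(\fa)<0$. The ring $\Rb$ is a product of complete normal local domains of dimension $d$. By Lemma~\ref{lem:tilt}(ii), we may assume that $v$ is centered at a maximal ideal of $\Rb$.

If $R$ is normal, we take $\fa=\{f\in R:v(f)\geq m\}$ with $m\gg0$. Since $\dv\sigma\geq0$ and $\vol(v)>0$, formula \eqref{eq:formula} and Theorem~\ref{thm:approx} give $\Sigma(\fa)<0$.

Suppose that $R$ is not normal. The conductor $\fc=\Hom_R(\Rb,R)$ satisfies $(S_2)$, so $\fc=\Rb(-D)$. As $\fc\subseteq\m$, the divisor $D$ meets every component of $\Spec\Rb$.

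\smallskip
\emph{Step 1: the choice of $\sigma$.}
Choose a section $\tau$ of $\cO(r(K_{\Rb}+D))$ that is a generator at exactly those generic points of $D$ where $\sigma$ is not. Choose $x\in\m$ lying in no component of $D$. Replacing $\sigma$ by $\sigma+x^N\tau$, with $N\gg0$, leaves $A_\sigma(v)$ unchanged and makes $\sigma$ a generator at all generic points of $D$. Thus we may assume that $A_\sigma(\ord_P)\leq0$ for every component $P$ of $D$.

\smallskip
\emph{Step 2: an ideal of $\Rb$.}
Let $(P_j,w_j)$ run over the finitely many pairs consisting of a component $P_j$ of $D$ and a Rees valuation $w_j$ of $\m(\Rb/P_j)$. Lemma~\ref{lem:tilt} attaches valuations $u_{j,b}$ to each pair. For $b\gg0$ these are distinct from one another and from $v$, and
\[
 u_{j,b}(\m)=w_j(\m),\qquad u_{j,b}(\fc)\geq b,\qquad A_\sigma(u_{j,b})\leq C,
\]
where $C>0$ is independent of $b$. Put
\[
 \fb_m=\{f\in\Rb: v(f)\geq m\text{ and }u_{j,b}(f)\geq m\,w_j(\m)\text{ for all }j\}.
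\]
Then $\m^m\subseteq\fb_m$. By Lemma~\ref{lem:tilt}(i), the image of $\fb_m$ in each $\Rb/P_j$ is integral over $\m^m(\Rb/P_j)$.

Apply Section~\ref{sec:concentration} to each factor of $\Rb$, computing lengths over $R$. Let $\gamma$ and $\gamma_j$ be the limiting degrees of $v$ and $u_{j,b}$; they depend on $b$. Fix a nonzerodivisor $z\in\fc$. By \eqref{eq:gamma} and $\m^m\subseteq\fb_m$,
\[
 b\,\gamma_j\leq\mu(\dv z)\leq e(\m;\dv z),\qquad
 \gamma+\sum_jw_j(\m)\gamma_j\geq\vol(v).
\]
Hence $\gamma_j=O(1/b)$ and $\gamma\geq\vol(v)-O(1/b)$. Since $D+\frac1r\dv\sigma$ is effective, Theorem~\ref{thm:approx} gives
\[
 \limsup_{m\to\infty}\frac{\Sigma(\fb_m)}{m^{d-1}}\leq\gamma A_\sigma(v)+C\sum_j\gamma_j\leq\vol(v)A_\sigma(v)+O(1/b).
\]
Choosing first $b$ and then $m$ large, we obtain $\fb=\fb_m$ with $\Sigma(\fb)<0$.

\smallskip
\emph{Step 3: descent to $R$.}
Integral dependence can be tested modulo minimal primes, so $\m^m$ generates a reduction of the image of $\fb$ in $\Rb/\fc$. Therefore, for some $n$,
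\[
 \fb^n=\m^m\fb^{n-1}+(\fc\cap\fb^n).
\]
Put $\fa=\m^{mn}+(\fc\cap\fb^n)$. This is an $\m$-primary ideal of $R$ contained in $\fb^n$. For any discrete valuation $u$ that is nonnegative on $\Rb$, the displayed identity shows that $m\,u(\m)=u(\fb)$ or $u(\fc\cap\fb^n)=n\,u(\fb)$. In either case $u(\fa)=u(\fb^n)$. Thus $\fa\Rb$ and $\fb^n$ have the same integral closure, and $\Sigma(\fa)=n^{d-1}\Sigma(\fb)<0$.
\end{proof}

\section{Applications}

We first treat lim-stability. Inequality \eqref{eq:laplace} below is a form of the exponential bound of Ma and Smirnov \cite{MS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R_n=R\fps{T_1,\dots,T_n}$, with maximal ideal $\m_n$. If $R$ is not reduced, then $\ell(R_P)\geq2$ for some minimal prime $P$, because $R$ has no embedded primes. As $R$ is equidimensional, the associativity formula for the ideals $PR_n+\m_n^j$, with $j\to\infty$, gives $\cLM(R_n)\geq2$ for all $n$. Thus a lim-stable $R$ is reduced.

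By Theorem~\ref{thm:criterion}, it remains to prove that $\Sigma(\fa)\geq0$ for every $\m$-primary $\fa$. Put $N(s)=\ell(R/\fa\pw s)$ and $V=e(\fa)/d!$. For real $\lambda,\tau>0$, consider the $\m_n$-primary ideal
\[
 I_\lambda=\sum_{\alpha\in\mathbb Z_{\geq0}^n}\fa\pw{\lambda-\tau|\alpha|}T^\alpha R_n,
 \qquad \ell(R_n/I_\lambda)=\sum_\alpha N(\lambda-\tau|\alpha|).
\]
Since $I_\lambda^j\subseteq I_{j\lambda}$ and $N(s)\sim Vs^d$, passing to a Riemann integral gives
\[
 \frac{e(I_\lambda)}{(d+n)!}\geq\lim_{j\to\infty}\frac{\ell(R_n/I_{j\lambda})}{j^{d+n}}=\tau^{-n}\int_0^\lambda Vs^d\frac{(\lambda-s)^{n-1}}{(n-1)!}\,ds.
\]
As $\tau\to0$, the product $\tau^n\ell(R_n/I_\lambda)$ tends to the same integral with $N(s)$ in place of $Vs^d$. Hence
\[
 \cLM(R_n)\geq\frac{\int_0^\lambda Vs^d(1-s/\lambda)^{n-1}\,ds}{\int_0^\lambda N(s)(1-s/\lambda)^{n-1}\,ds}.
\]
Fix $t>0$, set $\lambda=n/t$, and let $n\to\infty$. By dominated convergence,
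\begin{equation}\label{eq:laplace}
 1=\lim_{n\to\infty}\cLM(R_n)\geq\frac{\int_0^\infty Vs^de^{-ts}\,ds}{\int_0^\infty N(s)e^{-ts}\,ds}.
\end{equation}
Integration by parts and Proposition~\ref{prop:RR} now give
\[
 0\leq\int_0^\infty\bigl(N(s)-Vs^d\bigr)e^{-ts}\,ds=\tfrac12\Sigma(\fa)\,t^{-d}+O(t^{1-d})\qquad(t\to0).
\]
Therefore $\Sigma(\fa)\geq0$.
\end{proof}

For Theorem~\ref{thm:K} we use blowups of flag ideals, as in \cite{Mum,Oda2}. Recall the definition of the Donaldson--Futaki invariant. Suppose that a test configuration for a power of $L$ has Hilbert polynomial $h_0j^d+h_1j^{d-1}+\cdots$ and weight polynomial $b_0j^{d+1}+b_1j^d+\cdots$. Its invariant is a positive multiple of $b_0h_1-b_1h_0$. K-semistability means that this number is always nonnegative.

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Suppose that the conclusion fails for $R=\cO_{X,x}$. Theorem~\ref{thm:criterion} gives an ideal $\fa$ with $\Sigma(\fa)<0$. Let $\rho$ be a common multiple of the numbers $w(\fa)$, where $w$ runs over the Rees valuations, and put
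\[
 \cI_n=\sum_{i\geq0}\fa\pw{n-i/\rho}T^i\subseteq R[T].
\]
These ideals form a graded family, and $\cI_n$ lies between $(\fa,T^\rho)^n$ and its integral closure. Since $R[T]$ is reduced and excellent, the algebra $\bigoplus_n\cI_n$ is finitely generated. Choose $n_0$ such that $\cI=\cI_{n_0}$ satisfies $\cI^j=\cI_{n_0j}$ for all $j$. By Proposition~\ref{prop:RR},
\[
 \ell(R[T]/\cI^j)=\rho\int_0^{n_0j}\ell(R/\fa\pw s)\,ds=\alpha j^{d+1}+\beta j^d+O(j^{d-1}),
 \qquad \beta=\frac{\rho\,n_0^d\,\Sigma(\fa)}{2\,d!}<0.
\]

Regard $\cI$ as an ideal sheaf on $X\times\mathbb A^1$ with cosupport $(x,0)$. Let $\mathcal X$ be its blowup and $E$ the exceptional Cartier divisor. For $q\gg0$, the bundle $L^q(-E)$ is ample over $\mathbb A^1$ and defines a test configuration for $(X,L^q)$. For $j\gg0$, the sections of its $j$-th power are those of $L^{qj}\otimes\cI^j$. By Serre vanishing, they form a submodule of $H^0(X,L^{qj})[T]$ of colength $\ell(R[T]/\cI^j)$. The weight polynomial is therefore $-\ell(R[T]/\cI^j)$, independently of $q$.

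If $h^0(X,L^j)=c_0j^d+c_1j^{d-1}+\cdots$, then the Donaldson--Futaki invariant has the sign of
\[
 \beta c_0q^d-\alpha c_1q^{d-1}.
\]
This is negative for $q\gg0$, so $(X,L)$ is not K-semistable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lech-stable}]
For the first assertion we may assume that $R$ is complete. Apply the hypothesis to the ideals $\overline{\fa^n}$ with $n\gg0$. By \eqref{eq:integer}, we get $\Sigma(\fa)\geq\sum_wd_w(\fa)$ for every $\m$-primary $\fa$. Since $\dv\sigma\geq0$, formula \eqref{eq:formula} shows that the valuation ideals $\fa_m$ of $v$ satisfy
\[
 \sum_wd_w(\fa_m)A_\sigma(w)\geq d_v(\fa_m).
\]
Divide by $m^{d-1}$ and let $m\to\infty$. Theorem~\ref{thm:approx} and Proposition~\ref{prop:concentration} give $\vol(v)A_\sigma(v)\geq\vol(v)$, so $A_\sigma(v)\geq1$.

If $R$ has isolated singularities, then $A_\sigma(v)\geq1$ also holds for valuations centered on the regular punctured spectrum. Every pluricanonical form thus extends to every model. For a generator of $\cO(rK_R)$, this says that $R$ is canonical. For forms of weight one, it says that $H^0(Y,\omega_Y)=\omega_R$ for every model $Y$, which for Cohen--Macaulay $R$ is pseudo-rationality.
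\end{proof}

\section{Examples of semistable rings}\label{sec:examples}

\subsection{Complete intersections in characteristic two}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
After completing, write $R=S/(f_1,\dots,f_c)$, where $(S,\n)=k\fps{x_1,\dots,x_{d+c}}$ and $d=\dim R$. Fedder's criterion \cite{Fed} says that $f=f_1\cdots f_c\notin\n^{[2]}$.

For $0\leq i<2^c$ with binary digits $i_1,\dots,i_c$, put
\[
 g_i=f_1^{i_1}\cdots f_c^{i_c},\qquad i'=2^c-1-i,\qquad F_i=(g_j:j\geq i)+F_{2^c},
\]
where $F_{2^c}=(f_1^2,\dots,f_c^2)$. Each $F_i/F_{i+1}$ is a cyclic $R$-module generated by $g_i$. Two indices with sum at least $2^c$ share a nonzero binary digit. Hence
\begin{equation}\label{eq:pairing}
 g_ig_{i'}=f,\qquad F_{i+1}F_{i'}+F_iF_{i'+1}\subseteq F_{2^c}.
\end{equation}
For an ideal $\fa\subseteq R$ of finite colength, with inverse image $\tilde\fa\subseteq S$, let $\fa_{(i)}\subseteq R$ be the image of $(\tilde\fa^{[2]}+F_{i+1}):g_i$. Since Frobenius is flat on $S$, filtering $S/\tilde\fa^{[2]}$ by the $F_i$ gives
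\begin{equation}\label{eq:sum}
 \sum_{i=0}^{2^c-1}\ell(R/\fa_{(i)})=\ell(S/\tilde\fa^{[2]})=2^{d+c}\,\ell(R/\fa).
\end{equation}

We claim that any two such ideals satisfy
\begin{equation}\label{eq:intersection}
 \fa_{(i)}\cap\fb_{(i')}\subseteq\fa\fb.
\end{equation}
Let $a\in S$ lift an element of the left side. Then $ag_i+y\in\tilde\fa^{[2]}$ and $ag_{i'}+y'\in\tilde\fb^{[2]}$ for some $y\in F_{i+1}$ and $y'\in F_{i'+1}$. Multiplying and using \eqref{eq:pairing}, we get $a^2f\in J^{[2]}$, where $J$ is the inverse image of $\fa\fb$. By flatness, $f\in(J:a)^{[2]}$. As $f\notin\n^{[2]}$, this forces $a\in J$, proving the claim.

Now let $I=\sum_jI_jT^j\subset R\fps T$ have finite colength, where $I_0\subseteq I_1\subseteq\cdots$ are ideals of $R$. Fix $i$, and put $A_j=(I_j)_{(i)}$ and $B_j=(I_j)_{(i')}$. The two flags that they induce on the finite-dimensional $k$-vector space $R/(A_0\cap B_0)$ have a common adapted basis. By \eqref{eq:intersection}, we have $A_0\cap B_0\subseteq I_0^2$, and a basis vector that first appears in $A_j$ and in $B_l$ lies in the coefficient ideal of $T^{j+l}$ in $I^2$. Such a vector therefore contributes at most $j+l$ to the colength of $I^2$. It follows that
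\[
 \ell(R\fps T/I^2)\leq\sum_j\ell(R/A_j)+\sum_l\ell(R/B_l).
\]
Averaging over $i$ and using \eqref{eq:sum}, we obtain
\[
 \ell(R\fps T/I^2)\leq2^{d+1}\,\ell(R\fps T/I).
\]
Applying this to $I,I^2,I^4,\dots$ gives $e(I)\leq(d+1)!\,\ell(R\fps T/I)$.

Finally, let $I$ be an arbitrary $(\m,T)$-primary ideal. As in \cite[\S3]{Mum}, put $I^*=\sum_jI_jT^j$, where $I_j$ is the image of $I:T^j$ in $R$. Then $I^*$ and $I$ have the same colength. Moreover $(I^*)^n\subseteq(I^n)^*$, so $e(I)\leq e(I^*)$. The inequality for $I$ follows from that for $I^*$.
\end{proof}

\subsection{Complex hypersurfaces}

\begin{proof}[Proof of Example~\ref{ex:complex}]
Choose a valuation ring $V$ with fraction field $\mathbb C$ and residue field $\kappa$ of characteristic $2$. Write $x=(x_1,\dots,x_n)$. The reduction of $f$ does not lie in $(x_1^2,\dots,x_n^2)$, so $\kappa\fps x/(f)$ is $F$-pure. It is semistable by Theorem~\ref{thm:two}.

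Let $I\subset\mathbb C[x,T]$ be an $(x,T)$-primary ideal containing $f$. Put $I_V=I\cap V[x,T]$, and let $I_\kappa$ be its image in $\kappa[x,T]$. The $V$-module $V[x,T]/I_V$ is finitely generated and torsion-free, hence free. Thus $I$ and $I_\kappa$ have the same colength.

For each $j$, the $V$-module $V[x,T]/(I_V^j,f)$ is finitely generated, so its rank is at most the dimension of its closed fibre. The multiplicity of $I$ modulo $f$ is therefore at most that of $I_\kappa$ modulo $f$. Semistability over $\kappa$ now gives the required inequality over $\mathbb C$.
\end{proof}

\end{document}
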